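\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Oh}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\setlist{topsep=4pt,itemsep=2pt,parsep=0pt}
\title{Dynamic Transshipment under Edge and Demand Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Transshipment, or uncapacitated minimum-cost flow, asks for the cheapest way to move given supplies to given demands in a weighted undirected graph. Its optimum is the earth mover's distance in the graph metric. With one unit of supply it is a shortest-path problem, and a constant approximation can be maintained in $n^\eps$ time per edge update [Haeupler, Long, and Saranurak, FOCS'24]. For general demands, the known fully dynamic methods either lose at least a logarithmic factor or spend time linear in the support of the demand.

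We give the first fully dynamic constant-factor approximation for transshipment in general graphs with sublinear update time. For any fixed $\eps>0$ and polynomially bounded data, our deterministic algorithm maintains a $2^{\poly(1/\eps)}$-approximate transport plan under edge and demand updates in $O(n^\eps)$ amortized time. It returns a cost estimate in $O(1)$ time and the destination of any unit of supply in $O(\log n)$ time. The algorithm combines the hub construction recently introduced for dynamic Steiner tree with a static procedure that finds one flow that stays competitive after \emph{every} short sequence of updates. We also obtain a constant-factor approximation with $O(dn^\eps)$ update time for earth mover's distance in $d$-dimensional $\ell_1$ and $\ell_2$, removing a logarithmic factor from the previous approximation ratio.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

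\section{Introduction}
In the \emph{transshipment problem}, each vertex of a weighted undirected graph holds some units of supply or of demand. We must pair supply units with demand units so as to minimize the sum of the distances between paired units. The problem contains shortest paths, metric bipartite matching, and the computation of the earth mover's ($1$-Wasserstein) distance. Its static complexity is well understood. Following Sherman~\cite{She17}, $(1+\delta)$-approximations were obtained in near-linear time~\cite{Li20,ASZ20}, and an exact solution can now be computed in almost-linear time~\cite{CKL22}, even deterministically~\cite{BCK23}. We study the \emph{fully dynamic} problem, in which edges are inserted and deleted and the supplies and demands change.

The case of a single unit of supply is the dynamic distance oracle problem. After a long line of work, Haeupler, Long, and Saranurak (HLS)~\cite{HLS24} obtained a deterministic oracle with stretch $2^{\poly(1/\eps)}$ and update time $O(n^\eps)$, and they named dynamic minimum-cost flow as a direction for future work. For general demands much less is known. Approximate minimum-cost flow can be maintained if edges are only inserted~\cite{CKL24} or only deleted~\cite{BCK24}. Fully dynamic constant-factor algorithms exist for points in Euclidean space of fixed dimension~\cite{GKP25}. In general graphs and in high dimension, the available tool is a tree embedding~\cite{FGH21,GJK25}, which loses at least a logarithmic factor. This leaves the following question.

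\begin{center}
\emph{Can an $O(1)$-approximate solution to transshipment be maintained in a fully dynamic\\ weighted graph, for arbitrary demands, in time sublinear in $n$ per update?}
\end{center}

We know of no earlier such algorithm even when the graph is fixed and only the demands change. The difficulty is that a solution has no locality: one new edge can make every pair of an optimal plan far too expensive.

\paragraph{Our Contribution.}
We show that general demands admit the same form of trade-off as a single unit.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex undirected graph with $m_0$ edges initially, and let $b$ be an integral demand. Suppose that $(G,b)$ undergoes edge insertions, edge deletions, weight changes, and demand transfers, that it stays feasible, and that the weights and the total supply are polynomially bounded. For every fixed $0<\eps<1$, a deterministic algorithm maintains a $2^{\poly(1/\eps)}$-approximate transport plan. Initialization and the first $T$ updates together take $O((n+m_0+T)n^\eps)$ time. After every update, cost queries take $O(1)$ time, and the mate of any given unit is returned in $O(\log n)$ time.
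\end{theorem}

The update time is independent of the number of vertices with nonzero demand, and one transfer may move polynomially many units. Theorem~\ref{thm:full} gives the explicit parameters. Two features of the statement appear to be necessary. The plan must be implicit, because four edge updates can force $\Omega(n)$ units to change mates (Remark~\ref{rem:implicit}). The ratio should also grow as $\eps\to0$. Indeed, two transfers simulate a distance query, so a fixed ratio with overhead $n^{o(1)}$ would answer $m$ distance queries with constant stretch in time $m^{1+o(1)}$. Abboud, Bringmann, Khoury, and Zamir~\cite{ABKZ22} give conditional lower bounds against this. We do not claim that our dependence on $\eps$ is optimal, and our update bound is amortized.

Our starting point is the dynamic Steiner tree algorithm of Giliberti, Hajiaghayi, Mahdavi, and Yang~\cite{GHMY26}. They join the places affected by recent updates to an artificial \emph{hub} at zero cost, solve the problem in this easier graph, and pay for the use of the hub by solving a small instance in an HLS vertex sparsifier. We keep this outline. Our main new ingredient is a static algorithm whose output is competitive with every small set of hub neighbors at once (Theorem~\ref{thm:robust}). With it, the small instance changes so slowly that we can solve it recursively.

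Locality-sensitive hashing carries the result to high-dimensional point sets.

\begin{theorem}\label{thm:geom}
Let $b$ be an integral signed measure of total mass zero, supported on at most $n$ points of $\{1,\dots,\Delta\}^d$, where $d$, $\Delta$, and $\|b\|_1$ are $n^{O(1)}$. Initially $b=0$, and an update transfers mass between two points. For every fixed $0<\eps<1$ and $p\in\{1,2\}$, a randomized algorithm maintains a $2^{\poly(1/\eps)}$-approximate transport plan under the $\ell_p$ norm, with the queries of Theorem~\ref{thm:main}. For any oblivious sequence of $T=n^{O(1)}$ updates, with high probability it is correct throughout and takes $O((n+T)\,dn^\eps)$ total time.
\end{theorem}

For this update time, the best previous ratio we know of is $O_\eps(\log n)$ in expectation~\cite{GJK25}.

\subsection{Technical Overview}
We first review what existing tools give and then describe the three steps of our algorithm.

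\paragraph{Baselines.}
Let $s$ be the number of vertices with nonzero demand. One can maintain an HLS sparsifier on these vertices and solve transshipment in it after every update. This gives a constant ratio but takes time $sn^\eps$. One can instead evaluate the transport cost in a dynamic tree embedding, and thereby inherit its stretch. Table~\ref{tab} compares these options with the known results.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Method & Setting & Approximation & Update time\\
\midrule
\cite{CKL24,BCK24} & graphs, partially dynamic & $1+\delta$ & $m^{o(1)}$\\
Sparsifier \cite{HLS24} + static solver & graphs & $2^{\poly(1/\eps)}$ & $O(sn^\eps)$\\
Tree embedding \cite{FGH21} & graphs & $(\log n)^{O(1/\eps)}$ exp. & $O(n^\eps)$\\
\cite{GKP25} & $\ell_2$, fixed $d$ & $O(1/\eps)$ exp. & $O(n^\eps)$\\
\cite{GJK25} & $\ell_2$, any $d$ & $O_\eps(\log n)$ exp. & $\Oh(n^\eps+d)$\\
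\midrule
Theorem~\ref{thm:main} & graphs & $2^{\poly(1/\eps)}$ & $O(n^\eps)$\\
Theorem~\ref{thm:geom} & $\ell_1$ or $\ell_2$, any $d$ & $2^{\poly(1/\eps)}$ & $O(dn^\eps)$\\
\bottomrule
\end{tabular}
\caption{Dynamic transshipment for fixed $\eps$ and $\delta$. The third row gives the stretch and update time of the embedding itself. The bound of~\cite{GKP25} is worst case, and the others are amortized.}
\label{tab}
\end{table}

\paragraph{The hub and a robust flow.}
Divide time into phases of $B$ updates, and let $X$ be the set of vertices touched in the current phase. Join $X$ to a hub by zero-weight spokes. The optimum $\OPT_X$ of the phase-start instance in this graph is a lower bound on the current optimum, whatever the updates were.

For Steiner tree, a good solution with the hub can be carved out of a frozen phase-start tree~\cite{GHMY26}. This fails for a frozen optimal flow. Consider a path $s_1,t_1,\dots,s_j,t_j$ with one supply unit at each $s_i$ and one demand unit at each $t_i$. Give the edges $s_it_i$ a large weight $W$ and the other edges weight $1$. The optimal flow uses only heavy edges. Once a unit edge $t_js_1$ is inserted, the optimal flow uses none of them.

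We therefore freeze a different flow. Before the phase begins, we compute a set $Z$ of $\Oh(B)$ vertices and a flow that meets all demands outside $Z$ at cost at most $4\OPT_X$, for every $X$ of size at most $2B$. We build $Z$ in $O(\log n)$ rounds. Each round adds a net that hits every ball carrying a noticeable share of the cost of the current flow. To see that this makes progress, we split an optimal dual potential into two parts. One part vanishes on $X$ and is worth at most $2\OPT_X$. The other is supported on $|X|$ balls that miss the net, so it is worth at most half the current cost.

\paragraph{A slowly changing residual demand.}
The frozen flow is supported on a forest. We cut this forest into small pieces, each adjacent to at most two vertices of $Z$. Every touched vertex joins $Z$, which splits one piece. The flow that we keep is then still valid in the current graph. The \emph{residual demand} that it leaves lives on $Z$ and changes in $O(1)$ coordinates per update. Since the residual demand is the true demand minus the divergence of a cheap flow, it can be routed at cost at most five times the current optimum.

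\paragraph{Recursion.}
The residual demand, placed in an HLS sparsifier for $Z$, is again a fully dynamic transshipment instance. With $B$ equal to an $n^{-\gamma}$ fraction of the instance size, it is smaller by a factor $n^{\Omega(\gamma)}$, while the number of updates grows only by $n^{O(\gamma^2)}$. After $O(1/\gamma)$ levels we can afford to recompute from scratch. Each level loses a constant factor.

\subsection{Related Work}
\paragraph{Dynamic flows and transport.}
The partially dynamic algorithms~\cite{CKL24,BCK24} also handle capacities and directed edges, which we do not. Xu and Ding~\cite{XD24} maintain an exact transport plan with at least linear update time. Goranci et al.~\cite{GKP25} gave the first sublinear update time for Euclidean bichromatic matching. In their setting of fixed dimension and unit masses, they obtain a better constant than ours and maintain the matching explicitly.

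\paragraph{Vertex sparsification.}
Periodic rebuilding combined with recursion on a smaller graph is an established technique for dynamic distances~\cite{CGH20,FGH21,FGNS23,KMP24}. There the smaller graph has to represent a few queried vertices. Here it also has to represent a demand that may cover the whole graph. Our pieces are a form of the tree clusters in~\cite{Fre85,AHLT05}.

\paragraph{Sparse approximation and clustering.}
Minimizing $\OPT_X$ over small sets $X$ is the problem of approximating $b$ by a sparse vector in earth mover's distance. For nonnegative vectors this is $k$-median, a connection studied by Indyk and Price~\cite{IP11}. Our rounds resemble cost-proportional sampling for bicriteria clustering~\cite{ADK09}, and dynamic $k$-median algorithms also compare against solutions with slightly more centers~\cite{BCF25}. With signed demands the cost no longer splits into distances to nearest centers, which is why we argue in the dual. Our nets are weighted versions of the hitting sets of~\cite{ACIM99,RTZ05}.

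\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model and states the external results. Section~\ref{sec:robust} constructs the robust flow. Section~\ref{sec:dyn} describes and analyzes the dynamic algorithm. Appendix~\ref{app} proves Theorem~\ref{thm:geom}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Model and Assumptions}
\paragraph{Flows and plans.}
An \emph{instance} $(G,b)$ consists of a simple undirected graph $G=(V,E,w)$ with positive integer weights and a \emph{demand} $b\in\mathbb Z^V$. It is \emph{feasible} if $b$ sums to zero on every connected component. We write $d_G$ for distance, with $d_G=\infty$ between components and $d_G(v,\varnothing)=\infty$. A \emph{flow} $f$ assigns values $f(u,v)=-f(v,u)$ to each edge $uv$. Its divergence and cost are
\[
\dv f(v)=\sum_{u:\,uv\in E}f(v,u),\qquad w(f)=\sum_{uv\in E}w(uv)\,|f(u,v)|.
\]
The minimum cost of a flow with $\dv f=b$ is denoted by $\OPT(G,b)$.

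A vertex $v$ holds $|b(v)|$ numbered \emph{units}. They are supply units if $b(v)>0$ and demand units if $b(v)<0$. A \emph{plan} $\pi$ is a perfect matching between the supply units and the demand units. Its cost $d_G(\pi)$ is the sum of the distances between matched units. By integrality and path decomposition, the cheapest plan costs exactly $\OPT(G,b)$.

\paragraph{Updates.}
An update inserts an edge, deletes an edge, changes a weight, or \emph{transfers} demand by adding an integer to $b(u)$ and subtracting it from $b(v)$. The instance is feasible after each update, which is automatic if $G$ is connected. Weights are at most $W$ and the total supply is at most $D$, where $W,D=n^{O(1)}$. The number of updates is polynomial in $n$. Hidden constants may depend on $\eps$ and on the exponents in these bounds, and $\Oh$ hides powers of $\log n$. Real weights in $[1,W]$ can be rounded up at the cost of a factor $2$.

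Internally, we break updates into \emph{changes}. A change inserts an edge, deletes an edge, or resets $b$ at one vertex. It \emph{touches} the endpoints of that edge, or that one vertex. A \emph{batch} is a sequence of changes that leads from one feasible instance to another.

\paragraph{Maintained output.}
After each update the data structure represents one plan $\pi$ and a number $c$ with $d_G(\pi)\le c\le\alpha\OPT(G,b)$, where $\alpha$ is the approximation ratio. A cost query returns $c$. A mate query names a unit and returns its partner in $\pi$.

\subsection{Algorithmic Primitives}
We use two external results.

\begin{theorem}[{\cite[Theorem~1.1]{BCK23}}]\label{thm:mcf}
On an $m$-edge graph with integral demands and capacities bounded by $U$ and integral costs bounded by $C$, an exact minimum-cost flow can be computed deterministically in $m^{1+o(1)}\log U\log C$ time.
\end{theorem}

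\begin{theorem}[{\cite[Theorem~13.1(1)]{HLS24}}]\label{thm:hls}
Fix $0<\eta<1$. Let $G$ be an $N$-vertex graph with polynomially bounded positive integer weights under edge insertions and deletions, and let $U\subseteq V(G)$ be a designated set under vertex insertions and deletions. A deterministic data structure maintains an explicit weighted graph $H$ containing $U$, with $O((|U|+1)N^\eta)$ vertices and edges, such that
\[
d_G(u,v)\le d_H(u,v)\le\rho\,d_G(u,v)\quad\text{for all }u,v\in U,\qquad\text{where }\rho=2^{\poly(1/\eta)}.
\]
Starting from an edgeless graph and $U=\varnothing$, a sequence of $T=N^{O(1)}$ operations takes $O((N+T)N^\eta)$ total time.
\end{theorem}

Since $H$ is explicit, the time bound also limits the total number of modifications of $H$.

\subsection{Hub-Augmented Transshipment}
Let $(G,b)$ be feasible and let $Z\subseteq V$. Define
\[
\OPT_Z(G,b)=\min\{w(f):\dv f(v)=b(v)\text{ for all }v\notin Z\}.
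\]
This is the optimum in the graph obtained by adding a hub vertex with demand zero and joining it to each vertex of $Z$ by a zero-weight spoke. Call $\phi\colon V\to\mathbb R$ \emph{Lipschitz} if $|\phi(u)-\phi(v)|\le w(uv)$ on every edge. Linear programming duality gives
\begin{equation}\label{eq:dual}
\OPT_Z(G,b)=\max\{\langle\phi,b\rangle:\phi\text{ is Lipschitz and vanishes on }Z\}.
\end{equation}

\begin{lemma}[Hub lower bound]\label{lem:hub}
Suppose that the feasible instance $(G,b)$ arises from $(G^\circ,b^\circ)$ by changes that touch only vertices of $X$. Then $\OPT_X(G^\circ,b^\circ)\le\OPT(G,b)$.
\end{lemma}
\begin{proof}
Take an optimal flow for $(G,b)$ and erase it on all edges with both endpoints in $X$. Every other edge of $G$ is an edge of $G^\circ$ with the same weight. Outside $X$, the divergence is still $b$, which equals $b^\circ$ there.
\end{proof}

In the next lemma and in Section~\ref{sec:robust}, $G$ has at most $N\le n^2$ vertices and at most $N$ edges, and all weights and demands are $n^{O(1)}$.

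\begin{lemma}[Forest optimum]\label{lem:forest}
Given $Z$, an integral flow that attains $\OPT_Z(G,b)$ and is supported on a forest can be computed deterministically in $Nn^{o(1)}$ time. In particular, $\OPT_Z(G,b)$ is an integer.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:mcf} to the graph with the hub. By optimality, pushing flow around a cycle of the support leaves the cost unchanged up to the moment when the flow on some edge becomes zero. We insert the support edges one at a time into a link--cut forest~\cite{ST83} and cancel each cycle in this way as it appears. This takes $O(N\log N)$ time. On a forest, the flow on an edge is the total demand on one side of it, so the result is integral. Finally, we remove the hub.
\end{proof}

\section{Robust Flow Algorithm}\label{sec:robust}
In this section $(G,b)$ is a fixed feasible instance, and we write $d=d_G$ and $\OPT_Z=\OPT_Z(G,b)$. We first construct nets, then show that one net halves the excess cost, and then iterate. For $x\in V$ and $Y\subseteq V$, let
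\[
\operatorname{Ball}(x,Y)=\{v\in V: d(x,v)<d(x,Y)\}.
\]

\begin{lemma}[Net]\label{lem:net}
Let $\mu\colon V\to\mathbb Z_{\ge0}$ have total mass $M>0$, and let $q\ge1$ be an integer. In $\Oh(N\lceil N/q\rceil^2)$ time one can deterministically find a set $Y$ of $O(q\log n)$ vertices such that $\mu(\operatorname{Ball}(x,Y))\le M/q$ for every $x\in V$.
\end{lemma}
\begin{proof}
Put $p(v)=\mu(v)/M+1/|V|$, so that $p(V)=2$, and let $\kappa=\lceil N/q\rceil$. From each $x$, run Dijkstra's algorithm until the set $S_x$ of settled vertices satisfies $p(S_x)\ge1/q$ or the component of $x$ is exhausted. Because $p\ge1/N$ everywhere, $|S_x|\le\kappa$. We sort the adjacency lists once and keep in the heap only the lightest unscanned edge of each settled vertex. Each extraction then settles a vertex or discards an edge between two settled vertices, so one search takes $\Oh(\kappa^2)$ time.

Choose $Y$ greedily to hit every set $S_x$ with $p(S_x)\ge1/q$. Any $j$ such sets have total $p$-mass at least $j/q$, counted with multiplicity, so some vertex lies in at least $j/(2q)$ of them. The greedy algorithm therefore stops after at most $2q\ln N+1$ choices, and it takes $\Oh(N\kappa)$ time.

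If $p(S_x)<1/q$, then $S_x$ is the whole component of $x$ and contains $\operatorname{Ball}(x,Y)$. Otherwise $S_x$ contains some $y\in Y$. Every vertex of the ball is strictly closer to $x$ than $y$ is, so it was settled before $y$. The ball then lies in $S_x$ minus its last vertex, a set of $p$-mass less than $1/q$. In both cases $\mu(\operatorname{Ball}(x,Y))/M\le p(\operatorname{Ball}(x,Y))<1/q$.
\end{proof}

The following lemma is the core of the paper. The set $X$ occurs only in its analysis.

\begin{lemma}[Halving]\label{lem:halve}
Let $k\ge1$, and let $f$ attain $\OPT_Z$ with cost $C>0$. Define
\[
\mu(v)=\sum_{u:\,uv\in E}w(uv)\,|f(u,v)|,
\]
and let $Y$ be the net of Lemma~\ref{lem:net} for $\mu$ and $q=4k$. Then every $X\subseteq V$ with $|X|\le k$ satisfies
\[
\OPT_{Z\cup Y}\le2\OPT_X+C/2.
\]
\end{lemma}
\begin{proof}
Let $\phi$ attain the maximum in~\eqref{eq:dual} for $Z\cup Y$. Consider the smallest and largest Lipschitz extensions~\cite{McS34} of its restriction to $X$:
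\[
\phi^-(v)=\max_{x\in X}\bigl(\phi(x)-d(x,v)\bigr),\qquad
\phi^+(v)=\min_{x\in X}\bigl(\phi(x)+d(x,v)\bigr).
\]
On a component that misses $X$ they equal $-\infty$ and $+\infty$. Since $\phi$ is Lipschitz, $\phi^-\le\phi\le\phi^+$. Let $\psi(v)$ be the point of the interval $[\phi^-(v),\phi^+(v)]$ nearest to zero, that is,
\[
\psi(v)=\max\bigl\{\phi^-(v),\min\{0,\phi^+(v)\}\bigr\}.
\]
This function has four properties.
\begin{enumerate}[label=(\roman*)]
\item It is Lipschitz. On each component it is either zero or built from Lipschitz functions by maxima and minima.
\item It equals $\phi$ on $X$, where $\phi^-=\phi=\phi^+$.
\item It vanishes on $Z$, where the interval contains $\phi(v)=0$.
\item Its support $A$ lies in $\bigcup_{x\in X}\operatorname{Ball}(x,Y)$. Indeed, $\psi(v)\ne0$ means $\phi^-(v)>0$ or $\phi^+(v)<0$. In either case some $x\in X$ has $d(x,v)<|\phi(x)|$. Also $|\phi(x)|\le d(x,Y)$, because $\phi$ is Lipschitz and vanishes on $Y$.
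\end{enumerate}
The total mass of $\mu$ is $2C$, so (iv) gives $\mu(A)\le k\cdot 2C/(4k)=C/2$. Hence
\begin{align*}
\langle\psi,b\rangle
&=\langle\psi,\dv f\rangle &&\text{(by (iii), since $\dv f=b$ outside $Z$)}\\
&=\sum_{uv\in E}f(u,v)\bigl(\psi(u)-\psi(v)\bigr)\\
&\le\sum_{uv\in E:\ \{u,v\}\cap A\ne\varnothing}w(uv)\,|f(u,v)| &&\text{(by (i))}\\
&\le\mu(A)\le C/2.
\end{align*}
By (i) and (ii), the function $(\phi-\psi)/2$ is Lipschitz and vanishes on $X$. So~\eqref{eq:dual} gives $\langle\phi-\psi,b\rangle\le2\OPT_X$. Adding the two bounds proves the lemma, since $\langle\phi,b\rangle=\OPT_{Z\cup Y}$.
\end{proof}

\begin{theorem}[Robust flow]\label{thm:robust}
Given $k\ge1$, a deterministic algorithm computes a set $Z$ of $O(k\log^2n)$ vertices and an integral flow $f$, supported on a forest, such that $\dv f=b$ outside $Z$ and
\[
w(f)\le4\OPT_X\qquad\text{for every }X\subseteq V\text{ with }|X|\le k.
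\]
It runs in $Nn^{o(1)}+\Oh(N\lceil N/k\rceil^2)$ time.
\end{theorem}
\begin{proof}
Start with $Z_0=\varnothing$. In round $i$, compute a flow $f_i$ of cost $C_i=\OPT_{Z_i}$ by Lemma~\ref{lem:forest}. If $C_i=0$ or $2^i>C_0$, return $Z_i$ and $f_i$. Otherwise obtain $Z_{i+1}$ by adding the net of Lemma~\ref{lem:halve}. Since $C_0=n^{O(1)}$, there are $O(\log n)$ rounds, which gives the size and time bounds.

Fix $X$ with $|X|\le k$. Lemma~\ref{lem:halve} and induction give $C_i\le4\OPT_X+2^{-i}C_0$. At termination, either $C_i=0$ or $C_i<4\OPT_X+1$. Both $C_i$ and $\OPT_X$ are integers, so $C_i\le4\OPT_X$.
\end{proof}

\section{Fully Dynamic Algorithm}\label{sec:dyn}
We present the algorithm in Section~\ref{sec:alg}. Sections~\ref{sec:pieces} and~\ref{sec:plan} treat its two components, the upkeep of the retained flow and the assembly of a plan. The approximation ratio is bounded in Section~\ref{sec:apx} and the running time in Section~\ref{sec:time}.

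\subsection{Algorithm}\label{sec:alg}
\paragraph{Parameters.}
Set
\[
\gamma=\eps/4,\qquad\eta=\gamma^2/20,\qquad K=\lceil n^\gamma\rceil,\qquad N_0=\lceil n^{1+2\eta}\rceil,
\]
and define $B_\ell=\lceil N_\ell/K\rceil$ and $N_{\ell+1}=\lceil B_\ell\,n^{3\eta}\rceil$. Let $L$ be the first index with $N_L\le K$. We assume that $n$ exceeds a suitable constant, since otherwise we can recompute from scratch. For $\ell<L$ we then have $N_{\ell+1}\le4N_\ell\,n^{3\eta-\gamma}\le N_\ell\,n^{-\gamma/2}$. Together with $N_0\le n^2$ and $N_{L-1}>n^\gamma$, this gives
\begin{equation}\label{eq:L}
L+1\le4/\gamma.
\end{equation}
We also fix a scaling factor $\lambda=DN_0$ and a weight cap $\Lambda=\lambda Dn^2W$. Every sparsifier below is an instance of Theorem~\ref{thm:hls} with parameter $\eta$, run on a graph padded to $N_0$ vertices and with weights at most $\Lambda$. All of them therefore have the same stretch bound $\rho=2^{\poly(1/\eps)}$.

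\paragraph{Levels.}
There are levels $0,\dots,L$. Level $\ell$ holds an instance on $N_\ell$ vertex \emph{slots} that has at most $N_\ell$ edges after each batch. Each level is created once, with no edges and zero demand. It then receives batches from the level before it.

The graph of each level is a \emph{normalized} sparsifier. To normalize $H$, we round its weights up to integers, discard edges of weight above $\Lambda$, and keep only the lightest edge among parallel ones. A vertex occupies one slot for as long as it belongs to $H$. Free slots are isolated and have demand zero. One modification of $H$ causes $O(1)$ changes to the normalized graph and takes $O(\log n)$ time.

To feed level $0$, we multiply the input weights by $\lambda$ and maintain a sparsifier whose designated set consists of all $n$ input vertices. It has size $O(nN_0^\eta)\le N_0$. Level $0$ holds its normalization together with the input demand. The initial input is loaded as one batch.

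We now describe a level $\ell<L$. We write $(G,b)$ for its current instance, $N=N_\ell$, and $B=B_\ell$. The level works in phases, and a phase ends as soon as it has received more than $B$ changes.

\paragraph{Frozen structures.}
A phase begins by applying Theorem~\ref{thm:robust} with $k=2B$ to the instance $(G^\circ,b^\circ)$ at that moment. This yields a set $Z^\circ$ and a flow $f$. Let $F$ be the forest on all slots whose edges are the support of $f$, and root each of its trees arbitrarily. Both $f$ and $F$ stay fixed during the phase.

\paragraph{Active vertices and pieces.}
We maintain a set $Z\supseteq Z^\circ$ of \emph{active} vertices that contains every vertex touched in the phase. The components of $F-Z$ are the \emph{pieces}. A \emph{lower neighbor} of a piece is an active vertex whose parent lies in the piece. We keep $Z$ \emph{tidy}, meaning that every piece has at most $K$ vertices and at most one lower neighbor. The only other possible neighbor of a piece in $F$ is the parent of its top vertex, so each piece has at most two neighbors.

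\paragraph{Routes and the residual demand.}
For a piece $C$, let $f_C$ be the restriction of $f$ to the edges with an endpoint in $C$. We decompose $f_C$ into \emph{routes}. A route carries a positive integer amount along a path, in the direction of $f$, from a vertex where $\dv f_C>0$ to a vertex where $\dv f_C<0$. We discard each route whose two ends are both active. The \emph{retained flow} $g$ is the sum of the remaining routes over all pieces, and the \emph{residual demand} is
\[
r=b-\dv g.
\]
The level keeps one sparsifier $H$ of $G$, with designated set $Z$, throughout the whole execution. The instance of level $\ell+1$ is the normalization of $H$ with demand $r$. Algorithm~1 collects these steps.

\begin{figure}[ht]
\hrule\smallskip
\textbf{Algorithm 1} Processing a batch at a level $\ell<L$
\smallskip\hrule\small
\begin{enumerate}[label=\arabic*:]
\item Apply the batch to $(G,b)$, and forward its edge changes to the sparsifier.
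\item \textbf{If} the current phase has now received more than $B$ changes, start a new phase:
\item \quad Compute $Z^\circ$, $f$, and $F$ by Theorem~\ref{thm:robust} with $k=2B$.
\item \quad Let $Z$ be a tidy extension of $Z^\circ$ (Lemma~\ref{lem:tidy}(a)), and compute the routes of all pieces.
\item \textbf{Else}, for each vertex $v$ touched by the batch that is not yet active:
\item \quad Activate $v$ and at most one more vertex of its piece (Lemma~\ref{lem:tidy}(b)).
\item \quad Replace the routes of that piece by the routes of the new pieces.
\item Update $w(g)$ and $r$, and make $Z$ the designated set of the sparsifier.
\item Send the net changes of the normalized sparsifier and of $r$ to level $\ell+1$, edge deletions first.
\end{enumerate}
\hrule
\end{figure}

\paragraph{The last level.}
After each nonempty batch, level $L$ computes an optimal flow by Lemma~\ref{lem:forest}. It decomposes this flow into routes as above, with $Z=\varnothing$. Its retained flow is thus optimal and its residual demand is zero. Writing $g_\ell$ for the retained flow of level $\ell$, the algorithm stores the estimate
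\[
c=\frac1\lambda\sum_{\ell=0}^{L}w(g_\ell).
\]

\subsection{Maintaining the Retained Flow}\label{sec:pieces}
We analyze one level under the assumption that its instance is feasible after every batch. Section~\ref{sec:apx} verifies this assumption.

\begin{lemma}[Tidy sets]\label{lem:tidy}
\begin{enumerate}[label=(\alph*)]
\item Any set $Z^\circ$ extends in $O(N)$ time to a tidy set of size at most $2(|Z^\circ|+N/K)$.
\item Let $Z$ be tidy and let $v$ lie in a piece $C$. In $O(K)$ time one can activate $v$ and at most one more vertex of $C$ so that $Z$ remains tidy.
\end{enumerate}
\end{lemma}
\begin{proof}
If a piece has two lower neighbors, then the highest vertex on the path between them lies in the piece. That vertex is their lowest common ancestor (LCA). So it suffices to make sure that the LCA of any two lower neighbors is active.

For (a), scan each tree bottom-up. Select a vertex whenever more than $K$ vertices of its subtree, itself included, are connected to it through unselected vertices. This selects at most $N/K$ vertices and leaves components with at most $K$ vertices each. Add $Z^\circ$, and then add all pairwise LCAs within each tree. The last step at most doubles the size and yields a set closed under LCAs.

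For (b), activate $v$. If $C$ has a lower neighbor $y$, also activate the LCA $a$ of $v$ and $y$, which lies in $C$. The new pieces are subsets of $C$. Their lower neighbors lie in $\{v\}$ or in $\{v,y,a\}$, respectively, and both sets are closed under LCAs. Only $O(K)$ edges of $F$ meet $C$, which gives the time bound.
\end{proof}

\begin{lemma}[Retained flow]\label{lem:retained}
After every batch, $g$ is a flow in the current graph $G$, the residual demand $r$ is supported on $Z$, and $|Z|=O(B\log^2n)$. Moreover,
\[
w(g)\le4\OPT(G,b)\qquad\text{and}\qquad\OPT(G,r)\le5\OPT(G,b).
\]
\end{lemma}
\begin{proof}
Let $X\subseteq Z$ be the set of vertices touched since the phase began. The phase has received at most $B$ changes, so $|X|\le2B$. Theorem~\ref{thm:robust} and Lemma~\ref{lem:tidy} now give the bound on $|Z|$.

Every edge used by a route has an endpoint outside $Z$. It has therefore not been changed in this phase, and it belongs to $G$ with its original weight. For a vertex $v$ in a piece $C$ we have $\dv f_C(v)=\dv f(v)=b^\circ(v)=b(v)$. Discarding routes with two active ends does not affect the divergence at $v$, so $r(v)=0$.

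Different pieces use disjoint sets of edges, and all routes follow the direction of $f$. Thus $w(g)$ is the sum, over retained routes, of amount times length, and
\begin{align*}
w(g)\le w(f)&\le4\OPT_X(G^\circ,b^\circ)&&\text{(Theorem~\ref{thm:robust})}\\
&\le4\OPT(G,b)&&\text{(Lemma~\ref{lem:hub})}.
\end{align*}
Subtracting $g$ from an optimal flow for $(G,b)$ gives a flow with divergence $r$ and cost at most $5\OPT(G,b)$.
\end{proof}

In particular, $H$ has size $O(B\log^2n\cdot N_0^\eta)\le N_{\ell+1}$, so it fits into the next level.

\begin{lemma}[Work at one level]\label{lem:work}
Apart from the sparsifier, starting a phase takes $\Oh(BK^3)$ time and alters $Z$ and $r$ at $\Oh(B)$ vertices. Within a phase, each change takes $\Oh(K^2)$ time and alters $Z$ and $r$ at $O(1)$ vertices.
\end{lemma}
\begin{proof}
To decompose $f_C$, start at a vertex with remaining excess and follow the remaining flow to a vertex with remaining deficit. Then subtract the largest possible amount along this path. Each step exhausts an edge or a vertex, so we obtain $O(|C|)$ routes in $O(|C|^2)$ time.

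Since $N\le BK$, Theorem~\ref{thm:robust} takes $\Oh(BK^3)$ time, and decomposing all pieces takes $O(NK)$ time. The old and the new residual demand are both supported on $\Oh(B)$ vertices.

Within a phase, a change touches at most two vertices. Activating one of them replaces a single piece $C$ by pieces of total size at most $K$. Every old or new route involved has its active ends among the two neighbors of $C$ and the two newly active vertices. So $r$ is altered at no more than four vertices. Resetting $b(v)$ at an active vertex $v$ alters only $r(v)$.
\end{proof}

\subsection{Assembling the Plan}\label{sec:plan}
We next turn a plan for the residual demand into a plan for $b$. Discarding the routes between active vertices ensures that a query never has to visit the next level twice.

\begin{lemma}[Composition]\label{lem:compose}
The total supply of $r$ is at most that of $b$. Every plan $\pi'$ for $r$ induces a plan $\pi$ for $b$ with
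\[
d_G(\pi)\le w(g)+d_G(\pi').
\]
A mate query to $\pi$ takes $O(\log n)$ time and at most one mate query to $\pi'$. The supporting structures can be maintained within the time bounds of Lemma~\ref{lem:work}.
\end{lemma}
\begin{proof}
View a retained route of amount $a$ as $a$ numbered parallel \emph{strands}. At a vertex $v\notin Z$, exactly $b(v)$ strands start if $b(v)>0$, exactly $-b(v)$ strands end if $b(v)<0$, and no other strand has $v$ as an end. Listing these strands in some order identifies each unit at $v$ with one strand.

A strand with no active end joins a supply unit to a demand unit, and we match these two units. Every other strand has exactly one active end, and we say that it \emph{delivers} its unit there. For $z\in Z$, let $P(z)$ list the supply units located at $z$ or delivered to $z$. Let $Q(z)$ be the corresponding list of demand units. Each unit not yet matched occurs in exactly one list, and
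\[
|P(z)|-|Q(z)|=b(z)-\dv g(z)=r(z).
\]
Match the $j$th entries of $P(z)$ and $Q(z)$ for all $j\le\min\{|P(z)|,|Q(z)|\}$. Identify the $|r(z)|$ leftover entries, in order, with the units of $r$ at $z$. This proves the first claim. Matching the leftover entries according to $\pi'$ completes the plan $\pi$.

Each pair of $\pi$ is joined by a walk made of at most two strands and at most one shortest path between a pair of $\pi'$. Every strand and every pair of $\pi'$ is used once, and the strands have total length $w(g)$. This proves the cost bound.

Store each list in a balanced search tree with subtree sums. The tree has one node for each route, and one node for the units located at an active vertex itself. Every route points to its nodes at both of its ends. In $O(\log n)$ time we can then convert between a list position and a strand, and we can insert, delete, or resize a node. A mate query follows at most one strand to a list, queries $\pi'$ if the position is a leftover one, and follows at most one strand out of a list.
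\end{proof}

At level $L$ there are no active vertices, so the strands form a plan by themselves. Applying the lemma to levels $L-1,\dots,0$ in turn defines the maintained plan.

\subsection{Approximation Analysis}\label{sec:apx}
Fix a moment after an update. Let $o^*$ be $\lambda$ times the input optimum, and let $o_\ell$ be the optimum of the instance at level $\ell$.

\begin{lemma}\label{lem:levels}
The instance at each level $\ell$ is feasible, has total supply at most $D$, and satisfies $o_\ell\le(6\rho)^{\ell+1}o^*$.
\end{lemma}
\begin{proof}
We use induction on the updates and, within an update, on $\ell$. The bound on the supply follows from Lemma~\ref{lem:compose}. It also shows that if the input demand is zero, then all demands are zero and there is nothing more to prove. Otherwise,
\[
\lambda\le o^*\le\lambda DnW.
\]
Since $(6\rho)^{L+1}$ is a constant, we may assume that it is at most $n$. Hence $(6\rho)^{L+1}o^*\le\Lambda$.

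Suppose that the claim holds for some $\ell<L$. By Lemma~\ref{lem:retained}, the residual demand of level $\ell$ lives on $Z$ and has a plan of cost at most $5o_\ell$ in the graph of that level. Join each pair of this plan by a shortest path in $H$. The paths have total length at most $5\rho\,o_\ell$. There are at most $D$ of them and each has fewer than $N_0$ edges, so rounding adds at most $DN_0=\lambda$. Their total rounded length is thus at most
\[
5\rho\,o_\ell+\lambda\le(6\rho)^{\ell+2}o^*\le\Lambda.
\]
In particular, none of them uses an edge that was discarded for exceeding $\Lambda$. The paths therefore witness the claim for level $\ell+1$. The same argument applied to the input sparsifier gives $o_0\le\rho\,o^*+\lambda\le6\rho\,o^*$, which is the base case.
\end{proof}

\begin{theorem}\label{thm:apx}
For the current input $(G,b)$, the maintained plan $\pi$ and the estimate $c$ satisfy
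\[
\OPT(G,b)\le d_G(\pi)\le c\le5(6\rho)^{L+1}\OPT(G,b).
\]
\end{theorem}
\begin{proof}
Let $\pi_\ell$ be the plan at level $\ell$, and let $c_\ell$ be its cost in the graph of that level. Neither sparsification nor normalization decreases distances between designated vertices. So Lemma~\ref{lem:compose} gives $c_\ell\le w(g_\ell)+c_{\ell+1}$ for $\ell<L$. We also have $c_L\le w(g_L)=o_L$ and $\lambda\,d_G(\pi)\le c_0$. Therefore
\begin{align*}
\lambda\,d_G(\pi)\le\sum_{\ell=0}^Lw(g_\ell)=\lambda c
&\le4\sum_{\ell=0}^Lo_\ell&&\text{(Lemma~\ref{lem:retained})}\\
&\le4\sum_{\ell=0}^L(6\rho)^{\ell+1}o^*&&\text{(Lemma~\ref{lem:levels})}\\
&\le5(6\rho)^{L+1}o^*.
\end{align*}
Dividing by $\lambda$ gives the upper bounds. The lower bound holds for every plan.
\end{proof}

\subsection{Time and Space Analysis}\label{sec:time}
Consider initialization followed by $T$ input updates. Let $T_\ell$ be the total number of changes sent to level $\ell$. No sparsifier is restarted between phases, so we apply the bound of Theorem~\ref{thm:hls} once to its whole operation sequence.

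\begin{lemma}\label{lem:recourse}
For every level $\ell$, we have $N_0+T_\ell=O\bigl((n+m_0+T)\,n^{\gamma/2}\bigr)$.
\end{lemma}
\begin{proof}
Level $\ell<L$ starts at most $1+T_\ell/B_\ell$ phases. By Lemma~\ref{lem:work}, it performs $\Oh(B_\ell+T_\ell)$ sparsifier operations and alters its residual demand at most that many times. Theorem~\ref{thm:hls} then gives $T_{\ell+1}=\Oh((N_0+T_\ell)N_0^\eta)$. Since $N_0^\eta=O(n^{\eta+2\eta^2})$, for large $n$ we obtain
\[
N_0+T_{\ell+1}\le n^{2\eta}(N_0+T_\ell).
\]
In the same way, $N_0+T_0\le n^{2\eta}(N_0+m_0+T)$. Thus $N_0+T_\ell=O((n+m_0+T)\,n^{2\eta(L+2)})$. By~\eqref{eq:L},
\[
2\eta(L+2)\le\frac{\gamma^2}{10}\Bigl(\frac4\gamma+1\Bigr)\le\frac\gamma2.\qedhere
\]
\end{proof}

\begin{theorem}[Parameterized version of Theorem~\ref{thm:main}]\label{thm:full}
Fix $0<\eps<1$, and let $\rho$ be the stretch in Theorem~\ref{thm:hls} for $\eta=\eps^2/320$. In the model of Section~\ref{sec:prelim}, a deterministic algorithm maintains a $5(6\rho)^{16/\eps}$-approximate plan and cost estimate with
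\begin{itemize}
\item $O((n+m_0+T)n^\eps)$ total time for initialization and $T$ updates,
\item $O(1)$ worst-case time per cost query, and
\item $O(\eps^{-1}\log n)$ worst-case time per mate query.
\end{itemize}
\end{theorem}
\begin{proof}
The ratio follows from Theorem~\ref{thm:apx} and~\eqref{eq:L}, and it is $2^{\poly(1/\eps)}$. The estimate is stored explicitly. A mate query visits each level at most once, by Lemma~\ref{lem:compose}.

By Lemma~\ref{lem:work}, a level $\ell<L$ spends $\Oh((B_\ell+T_\ell)K^3)$ time outside its sparsifier. The sparsifier and its normalization take $\Oh((N_0+T_\ell)N_0^\eta)$ time, and the input sparsifier takes $\Oh((N_0+m_0+T)N_0^\eta)$ time. Level $L$ spends $\Oh(K^2)$ time on each of at most $T_L$ nonempty batches. By Lemma~\ref{lem:recourse}, the total is $\Oh((n+m_0+T)\,n^{7\gamma/2})$. This is within the claimed bound because $\eps=4\gamma$.
\end{proof}

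\begin{remark}[Space]
Restart the whole structure after every $n+\lfloor m'/2\rfloor$ updates, where $m'$ is the number of edges at the last restart. This keeps the total time bound. The work between two restarts, and hence the space, is $O((n+m')n^\eps)$. Throughout that period the current number $m$ of edges satisfies $m+n\ge m'/2$, so the space is $O((n+m)n^\eps)$.
\end{remark}

\begin{remark}[Explicit plans]\label{rem:implicit}
Take four stars of equal size with centers $u,u',v,v'$. Place one supply unit on each leaf of $u$ and $u'$, and one demand unit on each leaf of $v$ and $v'$. Start with the edges $uv$ and $u'v'$. Insert $uv'$ and $u'v$, and then delete $uv$ and $u'v'$. Every unit must change its mate in any plan of finite cost, and these four updates can be reversed and repeated. An explicit plan therefore needs $\Omega(n)$ amortized update time.
\end{remark}

\appendix
\section{High-Dimensional Point Sets}\label{app}
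We prove Theorem~\ref{thm:geom} by maintaining a graph on points and hash buckets. Building sparse graphs from locality-sensitive hashing is a known technique~\cite{IM98,HIS13}. We assume unit-cost real arithmetic for evaluating the hash functions.

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Let $a$ be a large constant, and let $\beta=\lceil32a/\eps\rceil$. Consider each scale $R=1,2,4,\dots$ up to the first one that is at least $d\Delta$, and put $s=\beta R$.

For $p=1$, a \emph{basic hash} maps a point to its cell in a uniformly shifted grid of side $s$. Points $x,y$ collide with probability $\prod_i(1-|x_i-y_i|/s)_+$. For $p=2$, it maps $x$ to $\lfloor(\langle\xi,x\rangle+u)/s\rfloor$, where $\xi$ is a standard Gaussian vector and $u$ is uniform in $[0,s)$~\cite{DIIM04}. The collision probability is then $\mathbb E\,(1-|\xi_1|\,\|x-y\|_2/s)_+$. In both cases it is at least $1-1/\beta$ for points within distance $R$, and at most $0.7$ for points at distance at least $s$.

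A \emph{table} concatenates $j=\lceil a\ln n\rceil$ independent basic hashes. We use $\lceil n^{\eps/4}\rceil$ independent tables per scale. In one table, a pair at distance at least $s$ collides with probability at most $n^{-a/3}$. A pair within distance $R$ collides with probability at least $e^{-2j/\beta}\ge n^{-\eps/8}$. Only $n^{O(1)}$ points ever occur, and they are independent of the hash functions. So for large $a$, a union bound shows that with high probability the following holds at every scale: points sharing a bucket are within distance $s$, and points within distance $R$ share some bucket.

Let $G$ have a vertex for each support point and for each nonempty bucket. Join each point to its buckets at scale $R$ by edges of weight $\beta R$. A step from one point to another through a bucket is at least as long as their distance. Conversely, distinct points $x,y$ share a bucket at the scale with $R/2<\|x-y\|_p\le R$. Hence
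\[
\|x-y\|_p\le d_G(x,y)\le4\beta\,\|x-y\|_p.
\]

To process an update, we insert the edges of any new support points, perform the transfer, and delete the edges of points that have left the support. This keeps the instance feasible. Reusing isolated vertices, $G$ needs $\Oh(n^{1+\eps/4})$ vertices. An update causes $\Oh(n^{\eps/4})$ graph updates, which are found in $\Oh(dn^{\eps/4})$ time. Applying Theorem~\ref{thm:main} to $G$ with parameter $\eps/4$ gives total time $O((n+T)\,dn^\eps)$. The ratio increases by the factor $4\beta=O(1/\eps)$.
\end{proof}

\end{document}
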